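\documentclass[11pt,leqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Su}{\mathbb S^1}
\newcommand{\Ha}{\mathscr H^1}
\newcommand{\Le}{\mathscr L}
\newcommand{\A}{\mathcal A}
\newcommand{\Sp}{\mathcal S}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\bw}{\mathbf w}
\DeclareMathOperator{\dv}{div}

\title[Line energies for the eikonal equation]{Lower semicontinuity and compactness of line energies for the eikonal equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

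\begin{abstract}
We prove that the line energy with cost $|m^+-m^-|^p$ on planar divergence-free unit vector fields is lower semicontinuous for every $1\le p\le3$, as conjectured by Ambrosio, De Lellis and Mantegazza. For $p<3$ we also show that no diffuse entropy production appears in the limit, so that minimizers exist. The proofs use the hypograph and the epigraph of the solution, and their Lagrangian representations, in every Lorentz frame.
\end{abstract}

\maketitle

\section{Introduction}
We consider the eikonal equation in an open set $\Omega\subset\R^2$,
\begin{equation}\label{E_eik}
|m|=1\quad\mbox{a.e.},\qquad \dv m=0,
\end{equation}
and, for $p>0$, the line energy
\begin{equation*}
I_p(m):=\int_{J_m}|m^+-m^-|^p\,d\Ha .
\end{equation*}
Here $J_m$ is the set of approximate jump points of $m$, with normal $n$ and traces $m^\pm$. Energies of this type were proposed by Aviles and Giga \cite{AG87}. The cubic cost arises from the singular perturbation problem that bears their name, and other costs describe walls in micromagnetics \cite{ARS,IM}.

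Since only the jumps are charged, the lower semicontinuity of $I_p$ on $\BV$ solutions, with respect to $L^1$ convergence, depends on $p$ in a delicate way. It holds for $p=3$ \cite{AG99,ADM}, thanks to the entropies of Jin and Kohn \cite{JK}. Ambrosio, De Lellis and Mantegazza \cite{ADM} showed that it fails for $p>3$ and conjectured that it holds for $1\le p\le3$. Ignat and Merlet \cite{IM} proved the conjecture for $p=2$, and for each $p\in[1,3]$ they found a lower semicontinuous energy whose cost agrees with the $p$-th power on small jumps. Bochard and Monteil \cite{BM} gave a counterexample for $0<p<1$. To our knowledge the cases $p\in[1,2)\cup(2,3)$ have remained open.

There is a second obstacle to the minimization of $I_p$. The energy does not charge the diffuse part of $Dm$, and for $p>1$ it does not control the sum of the small jumps. For this reason the minimizers in \cite{IM} are obtained for the relaxed functional. To minimize $I_p$ itself one has to go beyond $\BV$, and we do so in the following classes. We identify $\R^2$ with $\mathbb C$ and set $\T=\R/2\pi\mathbb Z$.

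\begin{definition}
An \emph{entropy} is a map $\Phi\in C^\infty(\Su;\R^2)$ such that $e^{it}\cdot\frac{d}{dt}\Phi(e^{it})=0$ for every $t$. We denote by $\A(\Omega)$ the set of solutions to \eqref{E_eik} for which
\begin{equation*}
\mu_\Phi=\mu_\Phi[m]:=\dv\Phi(m)
\end{equation*}
is a locally finite measure for every entropy $\Phi$. We denote by $\Sp(\Omega)$ the set of $m\in\A(\Omega)$ for which all these measures are concentrated on $J_m$.
\end{definition}

By the chain rule, $\BV_\loc$ solutions belong to $\Sp(\Omega)$. De Lellis and Otto \cite{DLO} proved that $J_m$ is rectifiable for every $m\in\A(\Omega)$, and conjectured that the entropy productions are always concentrated on it; see \cite{LLP} for a recent account. Concentration for a large class of entropies was obtained in \cite{LM} under the assumption $m\in B^{1/p}_{p,\infty}$ with $p<3$.

Our main result is the following.

\begin{theorem}\label{T_main}
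Let $1\le p\le3$ and let $(m_k)\subset\Sp(\Omega)$ satisfy $\sup_kI_p(m_k)<\infty$. Then $(m_k)$ is precompact in $L^1_\loc(\Omega)$. If $m_k\to m$ in $L^1_\loc(\Omega)$, then
\begin{enumerate}
\item[(i)] $m\in\A(\Omega)$ and $I_p(m)\le\liminf_kI_p(m_k)$;
\item[(ii)] if $p<3$, then $m\in\Sp(\Omega)$.
\end{enumerate}
\end{theorem}

This is an analogue for \eqref{E_eik} of the compactness and closure theorems in $\mathrm{SBV}$ \cite{AFP}. The bound on $I_p$ with $p<3$ prevents small jumps from accumulating into a diffuse entropy production.

Statement (ii) rests on the idea by which Marconi \cite{M_Burgers} proved the rectifiability of the entropy defect measure for the Burgers equation. The hypograph and the epigraph of the solution are represented separately as superpositions of curves. Both families carry the same defect measure, so one curve of each family passes through almost every point of that measure, and the two curves constrain the solution in opposite ways. The idea was adapted to a micromagnetics model in \cite{M_micro} and to the kinetic formulation \cite{JP} of \eqref{E_eik} in \cite{M_AG}.

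That kinetic formulation sees only the odd entropies, and our proof of (i) needs others. We therefore use the classical fact that the graph of a solution to $|\nabla u|=1$ is a null surface in Minkowski space, and we attach a hypograph and an epigraph to $m$ in every Lorentz frame. The second Fourier mode of the corresponding defect measure gives the cubic energy as measured in that frame. The main new observation is that, for $1\le p\le3$, the cost $|m^+-m^-|^p$ is the upper envelope of suitable multiples of these cubic costs (Lemma \ref{L_envelope}). Statement (i) then follows by taking a supremum of entropy productions, as in \cite{AG99,ADM,IM}; the curves are needed only for (ii).

Together with the counterexamples of \cite{ADM,BM}, statement (i) settles the conjecture.

\begin{theorem}\label{T_conj}
Let $p>0$. The functional $I_p$ is lower semicontinuous with respect to $L^1$ convergence on the $\BV$ solutions to \eqref{E_eik}, for every $\Omega$, if and only if $1\le p\le3$.
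\end{theorem}

Statement (ii) makes the direct method available.

\begin{corollary}\label{C_min}
Let $1\le p<3$, and let $\mathcal C$ be a closed subset of $L^1_\loc(\Omega;\Su)$ containing some $m\in\Sp(\Omega)$ with $I_p(m)<\infty$. Then $I_p$ attains its minimum on $\mathcal C\cap\Sp(\Omega)$.
\end{corollary}

For example, $\mathcal C$ can prescribe $m$ outside a subdomain, or impose the tangency condition $\dv(\mathbf 1_\Omega m)=0$ in $\R^2$. We do not prove (ii) for $p=3$, and we do not claim that $I_p$ coincides with the relaxed functional of \cite{IM} outside $\BV$.

\section{Kinetic formulation in a moving frame}\label{S_frames}
In this section we introduce the hypograph of $m$ in a Lorentz frame and compute the defect produced by a jump. We first recall two known results.

\begin{theorem}[\cite{DLO}]\label{T_DLO}
Let $m\in\A(\Omega)$. Then $J_m$ is countably $\Ha$-rectifiable, and $m$ has vanishing mean oscillation at $\Ha$-a.e.\ point of $\Omega\setminus J_m$. For every entropy $\Phi$,
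\begin{equation*}
\mu_\Phi\llcorner J_m=n\cdot\big(\Phi(m^+)-\Phi(m^-)\big)\,\Ha\llcorner J_m ,
\end{equation*}
and $|\mu_\Phi|(K)=0$ for every Borel set $K\subset\Omega\setminus J_m$ with $\Ha(K)<\infty$.
\end{theorem}

The second result is the compensated compactness argument of \cite{DKMO}, combined with Murat's lemma; see also \cite{IM}.

\begin{theorem}\label{T_comp}
Let $(m_k)\subset\A(\Omega)$ be such that, for every entropy $\Phi$, the measures $\mu_\Phi[m_k]$ are locally uniformly bounded. Then $(m_k)$ is precompact in $L^1_\loc(\Omega)$.
\end{theorem}

We call \emph{jump} a triple $(z^-,z^+,n)\in(\Su)^3$ with $z^+\ne z^-$ and $n\cdot z^+=n\cdot z^-$, and we write $[z]=z^+-z^-$ and $[\Phi]=\Phi(z^+)-\Phi(z^-)$. By Theorem \ref{T_DLO} applied to the identity, $(m^-,m^+,n)$ is a jump at $\Ha$-a.e.\ point of $J_m$. Up to exchanging $z^\pm$ and changing the sign of $n$, every jump has the form $z^\pm=e^{i(\alpha\pm\theta)}$, $n=e^{i\alpha}$, with $0<\theta\le\pi/2$.

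For an entropy $\Phi$ we write $\frac d{dt}\Phi(e^{it})=\ell_\Phi(t)\,ie^{it}$ and set $h_\Phi:=\ell_\Phi'$. Since $\Phi(e^{it})$ is periodic, the Fourier coefficients of $h_\Phi$ of order $0$ and $\pm1$ vanish. For a jump in the form above, an integration by parts gives
\begin{equation}\label{E_jump_h}
n\cdot[\Phi]=-\int_{-\theta}^\theta\ell_\Phi(\alpha+u)\sin u\,du=-\int_{-\theta}^\theta h_\Phi(\alpha+u)(\cos u-\cos\theta)\,du .
\end{equation}
As $\sin\theta-\theta\cos\theta\le\sin^3\theta$ and $|[z]|=2\sin\theta$, for $1\le p\le3$ we get
\begin{equation}\label{E_cubic}
|n\cdot[\Phi]|\le\tfrac14\|h_\Phi\|_\infty|[z]|^3\le\|h_\Phi\|_\infty|[z]|^p .
\end{equation}

We endow $\R^2\times\R$ with the Minkowski product $\langle(v,c),(v',c')\rangle=v\cdot v'-cc'$. A \emph{frame} is a pair $(b,\eta)\in[0,\infty)\times\Su$, to which we associate the vectors
\begin{equation*}
E_1=(\eta\cosh b,\sinh b),\qquad E_2=(i\eta,0),\qquad E_0=(\eta\sinh b,\cosh b).
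\end{equation*}
They are mutually orthogonal, and
\begin{equation*}
\langle E_1,E_1\rangle=\langle E_2,E_2\rangle=-\langle E_0,E_0\rangle=1,\qquad\det(E_1,E_2,E_0)=1 .
\end{equation*}
For $z\in\Su$ the vector $(z,1)$ is null. Hence
\begin{equation*}
(z,1)=\kappa(z)\,(\tilde z_1E_1+\tilde z_2E_2+E_0),\qquad\tilde z\in\Su,\qquad\kappa(z)=\cosh b-(z\cdot\eta)\sinh b\ge e^{-b}.
\end{equation*}
Taking the products with $E_1$ and $E_2$ we find the aberration formula
\begin{equation}\label{E_moebius}
\tilde z=\frac{w-a}{1-aw},\qquad\mbox{where } w=\bar\eta z,\quad a=\tanh(b/2).
\end{equation}
In particular $z\mapsto\tilde z$ is a diffeomorphism of $\Su$.

For $s\in\T$ let $P(s)=(v(s),c(s)):=E_1\cos s+E_2\sin s$, and define
\begin{equation*}
\chi(z,s):=\mathbf 1_{\{\tilde z\cdot e^{is}>0\}},\qquad\xi(z,s):=v(s)-c(s)z .
\end{equation*}
The \emph{hypograph} and the \emph{epigraph} of $m$ in the given frame are the subsets of $\Omega\times\T$ where $\chi(m(x),s)$ equals $1$ and $0$ respectively. The vector $\xi(m(x),s)$ plays the role of the characteristic velocity. For $b=0$ and $\eta=1$ we have $\tilde z=z$ and $\xi=e^{is}$, as in \cite{JP}. With the notation $y\wedge y'=y_1y_2'-y_2y_1'$ we have
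\begin{align}
z\cdot\xi(z,s)&=\langle P(s),(z,1)\rangle=\kappa(z)\,\tilde z\cdot e^{is},\label{E_dot}\\
\xi(z,s)\wedge\xi(z,s')&=\det\big(P(s),P(s'),(z,1)\big)=\kappa(z)\sin(s'-s).\label{E_wedge}
\end{align}
Given $\varphi\in C^\infty(\T)$ we set
\begin{equation*}
\Phi_\varphi(z):=\int_\T\varphi(s)\chi(z,s)\xi(z,s)\,ds .
\end{equation*}
This is an entropy. Indeed, its derivative along $\Su$ consists of a multiple of $iz$ and of two boundary terms. The latter are multiples of $\xi(z,s)$ with $\tilde z\cdot e^{is}=0$, so they are orthogonal to $z$ by \eqref{E_dot}. For $\tau\in\T$ we denote by $\Psi_\tau$ the entropy $\Phi_\varphi$ with $\varphi(s)=\cos(2s-\tau)$. All these objects depend on the frame.

\begin{lemma}\label{L_jump}
Fix a frame and a jump. Let $\tilde\alpha\in\T$ and $\tilde\theta\in(0,\pi/2]$ be such that $\{\tilde z^+,\tilde z^-\}=\{e^{i(\tilde\alpha\pm\tilde\theta)}\}$. Then there is $\epsilon\in\{-1,1\}$ such that, for every $\varphi\in C^\infty(\T)$,
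\begin{equation}\label{E_G}
n\cdot[\Phi_\varphi]=-\int_\T\varphi'G\,ds,\qquad G(s):=\epsilon\,\frac{|[z]|}{|[\tilde z]|}\,\big(|\sin(s-\tilde\alpha)|-\cos\tilde\theta\big)^+ .
\end{equation}
In particular
\begin{equation}\label{E_Psi}
n\cdot[\Psi_\tau]=-\frac\epsilon3\,|[z]|\,|[\tilde z]|^2\sin(2\tilde\alpha-\tau).
\end{equation}
Moreover, setting $M=n\cdot z^\pm$ and $N=(n,M)$,
\begin{equation}\label{E_size}
|[\tilde z]|^2=4\left(1+\frac{\langle N,E_0\rangle^2}{1-M^2}\right)^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
The vector $N$ is orthogonal to $(z^\pm,1)$, and $\langle N,N\rangle=1-M^2=|[z]|^2/4>0$. We can therefore write
\begin{equation*}
N=\rho\,(\tilde n_1E_1+\tilde n_2E_2+\tilde ME_0),\qquad\rho>0,\quad\tilde n\in\Su .
\end{equation*}
The orthogonality relations become $\tilde n\cdot\tilde z^\pm=\tilde M$. Hence $\tilde n=\pm e^{i\tilde\alpha}$ and $1-\tilde M^2=|[\tilde z]|^2/4$. From $\rho^2(1-\tilde M^2)=1-M^2$ we get $\rho=|[z]|/|[\tilde z]|$. Since $\langle N,E_0\rangle=-\rho\tilde M$, we also get \eqref{E_size}.

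Next, $n\cdot\xi(z^\pm,s)=\langle N,P(s)\rangle=\rho\,\tilde n\cdot e^{is}$, so that
\begin{equation*}
n\cdot[\Phi_\varphi]=\pm\rho\int_\T\varphi(s)\big(\chi(z^+,s)-\chi(z^-,s)\big)\cos(s-\tilde\alpha)\,ds .
\end{equation*}
Up to a global sign, and for a.e.\ $s$, the difference $\chi(z^+,s)-\chi(z^-,s)$ equals $\operatorname{sgn}\sin(s-\tilde\alpha)$ where $|\sin(s-\tilde\alpha)|>\cos\tilde\theta$ and vanishes elsewhere. Thus $n\cdot[\Phi_\varphi]=\int\varphi G'\,ds$, which is \eqref{E_G}. Finally,
\begin{equation*}
\int_{-\tilde\theta}^{\tilde\theta}\cos2u\,(\cos u-\cos\tilde\theta)\,du=\frac23\sin^3\tilde\theta .
\end{equation*}
For $\varphi(s)=\cos(2s-\tau)$ this yields $\int\varphi'G\,ds=\frac83\epsilon\rho\sin^3\tilde\theta\,\sin(2\tilde\alpha-\tau)$, and \eqref{E_Psi} follows.
\end{proof}

The next lemma is the source of the range $1\le p\le3$. We set
\begin{equation*}
K_p(b):=2^{p-3}\inf_{r\ge0}\frac{\cosh^2\big((r-b)^+\big)}{\cosh^{p-1}r}.
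\end{equation*}

\begin{lemma}\label{L_envelope}
Let $1\le p\le3$. For every jump,
\begin{equation}\label{E_envelope}
|[z]|^p=\max_{b,\eta}\,K_p(b)\,|[z]|\,|[\tilde z]|^2=\max_{b,\eta,\tau}\,3K_p(b)\,|n\cdot[\Psi_\tau]| .
\end{equation}
\end{lemma}

\begin{proof}
The second equality follows from \eqref{E_Psi}. For the first, we choose the sign of $n$ so that $M=\tanh r_0$ with $r_0\ge0$. Then $|[z]|=2/\cosh r_0$ and
\begin{equation*}
\frac{\langle N,E_0\rangle}{\sqrt{1-M^2}}=(n\cdot\eta)\cosh r_0\sinh b-\sinh r_0\cosh b\le-\sinh(r_0-b).
\end{equation*}
By \eqref{E_size} it follows that
\begin{equation}\label{E_contract}
|[\tilde z]|\le\frac2{\cosh\big((r_0-b)^+\big)},\qquad\mbox{with equality if $\eta=n$ and $b\le r_0$.}
\end{equation}
Hence $K_p(b)|[z]||[\tilde z]|^2\le2^p/\cosh^pr_0=|[z]|^p$ in every frame.

To obtain equality we take $\eta=n$ and look for $b\in[0,r_0]$ such that the infimum defining $K_p(b)$ is attained at $r_0$. If $r_0=0$ we take $b=0$, which works because $p\le3$. If $r_0>0$, since $0\le p-1\le2$ there is $b\in[0,r_0]$ with
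\begin{equation*}
2\tanh(r_0-b)=(p-1)\tanh r_0 .
\end{equation*}
For $r>0$ we have
\begin{equation*}
\frac d{dr}\log\frac{\cosh^2((r-b)^+)}{\cosh^{p-1}r}=\big(2Q(r)-(p-1)\big)\tanh r,\qquad Q(r):=\frac{\tanh((r-b)^+)}{\tanh r}.
\end{equation*}
The function $Q$ is nondecreasing: it vanishes for $r\le b$, and for $r>b$ its logarithmic derivative is $2/\sinh(2r-2b)-2/\sinh(2r)\ge0$. Since $2Q(r_0)=p-1$, the derivative above is nonpositive on $(0,r_0)$ and nonnegative on $(r_0,\infty)$. So $r_0$ is a minimum point.
\end{proof}

We will also use that the entropies $\Psi_\tau$ generate all the others.

\begin{lemma}\label{L_dense}
For every entropy $\Phi$ there are finite linear combinations $\Phi_j$ of entropies $\Psi_\tau$, taken in various frames, such that $\|h_\Phi-h_{\Phi_j}\|_\infty\to0$.
\end{lemma}

\begin{proof}
Fix a frame with $b>0$, and write $\tilde z=e^{i\tilde t(t)}$ for $z=e^{it}$. We compare \eqref{E_jump_h} with \eqref{E_Psi} for the jump $z^\pm=e^{i(t\pm\theta)}$, divide by $\theta^3$ and let $\theta\to0$. This gives
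\begin{equation*}
h_{\Psi_\tau}(t)=\pm4\,\tilde t'(t)^2\sin\big(2\tilde t(t)-\tau\big).
\end{equation*}
The sign does not depend on $\tau$, and hence by continuity it does not depend on $t$. By \eqref{E_moebius},
\begin{equation*}
(\tilde t')^2e^{2i\tilde t}=-\Big(\frac{d\tilde z}{dt}\Big)^2=\frac{(1-a^2)^2w^2}{(1-aw)^4}=(1-a^2)^2\sum_{k\ge2}\binom{k+1}3a^{k-2}\bar\eta^ke^{ikt}.
\end{equation*}
The real and imaginary parts of this function lie in the span of the $h_{\Psi_\tau}$. Multiplying by $\eta^k$ and integrating over $\eta\in\Su$, we see that $\cos kt$ and $\sin kt$ lie in the uniform closure of the span for every $k\ge2$. The smooth function $h_\Phi$ contains only these modes, so it lies in the closure too.
\end{proof}

\section{Lagrangian representation}\label{S_Lagr}
Throughout this section we fix a frame, a field $m\in\A(\Omega)$ and a finite nonnegative measure $\nu$ on $\Omega$ such that
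\begin{equation}\label{E_dom}
|\mu_\Phi|\le\|h_\Phi\|_\infty\,\nu\qquad\mbox{for every entropy }\Phi .
\end{equation}
We assume that, in the sense of distributions in $\Omega\times\T$,
\begin{equation}\label{E_kin}
\dv_x\big(\chi(m,s)\xi(m,s)\big)=\partial_s\sigma,\qquad\sigma=g\,(\nu\otimes\Le^1),
\end{equation}
where $g\in L^1(\nu\otimes\Le^1)$ is $\pi$-periodic in $s$. Our aim is to show that the defect lives on
\begin{equation}\label{E_Theta}
\Theta:=\Big\{x\in\Omega:\limsup_{r\to0}\frac{\nu(B_r(x))}r>0\Big\}.
\end{equation}
For $b=0$ this also follows from the description of the minimal kinetic measure in \cite{M_AG}. The proof below follows the scheme of \cite{M_Burgers,M_AG} and works in every frame.

We take a Borel representative of $m$, with values in $\Su$, that equals the Lebesgue value at every Lebesgue point. We take a Borel representative of $g$ such that $g(x,\cdot)$ is integrable and $\pi$-periodic for every $x$. The median
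\begin{equation*}
\bar g(x):=\inf\big\{\lambda\in\R:\Le^1(\{g(x,\cdot)>\lambda\})\le\pi\big\}
\end{equation*}
is a Borel function and satisfies $\pi|\bar g(x)|\le\|g(x,\cdot)\|_{L^1}$. Subtracting it from $g$ does not affect \eqref{E_kin}. We can thus assume that
\begin{equation}\label{E_median}
\Le^1(\{g(x,\cdot)>0\})\le\pi\quad\mbox{and}\quad\Le^1(\{g(x,\cdot)<0\})\le\pi\qquad\mbox{for every }x\in\Omega .
\end{equation}

\begin{definition}
A Lipschitz curve $\gamma=(\gamma_x,\gamma_s)$ in $\Omega\times\T$ is a \emph{hypograph curve} if the following holds for a.e.\ $t$ such that $\dot\gamma_x(t)\ne0$:
\begin{enumerate}
\item $\gamma_x(t)$ is a Lebesgue point of $m$;
\item $\chi\big(m(\gamma_x(t)),\gamma_s(t)\big)=1$;
\item $\dot\gamma_x(t)$ is a positive multiple of $\xi\big(m(\gamma_x(t)),\gamma_s(t)\big)$.
\end{enumerate}
\end{definition}

Since $\xi(z,s+\pi)=-\xi(z,s)$, and $\chi(z,s+\pi)=1$ implies $\chi(z,s)=0$, the curve $t\mapsto(\gamma_x(-t),\gamma_s(-t)+\pi)$ has the same properties with $\chi=0$. So the curves of the epigraph are obtained from those of the hypograph by a half turn and a reversal of time.

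\begin{lemma}\label{L_repr}
Let $B$ be an open ball with $\overline B\subset\Omega$. There is a Borel set $Z\subset B\times\T$ with $|\sigma|((B\times\T)\setminus Z)=0$ and the following property. For every $(x,s)\in Z$ there are a hypograph curve $\gamma:[t_1,t_2]\to B\times\T$ and times $t_1<t^-\le0\le t^+<t_2$ such that
\begin{enumerate}
\item $\gamma(0)=(x,s)$;
\item $[t^-,t^+]$ is the maximal interval containing $0$ on which $\gamma_x\equiv x$;
\item on $[t^-,t^+]$ the component $\gamma_s$ runs monotonically through an arc of length at most $\pi/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Step 1. We extend the divergence-free measure $(\chi\xi,-\sigma)$ from $B\times\T$ to $\R^2\times\T$. Here $\chi\xi$ stands for $\chi(m,s)\xi(m,s)\,\Le^2\otimes\Le^1$.

Let $B'$ be a ball with $\overline B\subset B'$ and $\overline{B'}\subset\Omega$, and let $\zeta\in C_c^\infty(B')$ equal $1$ on $B$. By \eqref{E_kin} the average of $\chi\xi$ over $s$ is divergence-free. On $B'$ it therefore equals $\nabla^\perp U$ for a Lipschitz function $U$. Set
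\begin{equation*}
R(x,s):=\int_0^s\nabla\zeta\cdot\big(\chi\xi-\nabla^\perp U\big)\,ds',
\end{equation*}
which is bounded and periodic in $s$. Since $\dv(U\nabla^\perp\zeta)=-\nabla\zeta\cdot\nabla^\perp U$, the finite measure
\begin{equation*}
\mathbf T:=\big(\zeta\chi\xi+U\nabla^\perp\zeta,\ -\zeta\sigma-R\big)
\end{equation*}
is divergence-free in $\R^2\times\T$. It coincides with $(\chi\xi,-\sigma)$ on $B\times\T$.

Step 2. We represent $\mathbf T$ by curves. Let $\varrho=\Le^2+\nu$ and write $\Le^2=d\,\varrho$, where $d$ is Borel, $0\le d\le1$, and $d=0$ at the points of $\Omega$ that are not Lebesgue points of $m$. Then $\mathbf T=V\,(\varrho\otimes\Le^1)$ for a Borel field $V$ such that
\begin{equation}\label{E_V}
V(x,s)=\big(d(x)\,\chi(m(x),s)\,\xi(m(x),s),\ -(1-d(x))\,g(x,s)\big)\qquad\mbox{on }B\times\T .
\end{equation}
Let $\bw=V/|V|$ where $V\ne0$, and $\bw=0$ elsewhere. The measure $|\mathbf T|$ is a stationary solution of the continuity equation with velocity $\bw$.

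We apply the superposition principle \cite[Theorem 8.2.1]{AGS}, after embedding $\T$ in $\R^2$. It provides a finite measure $\omega$ on $C([-2,2];\R^2\times\T)$, concentrated on absolutely continuous solutions of $\dot\gamma=\bw(\gamma)$, whose image under $\gamma\mapsto\gamma(t)$ is $|\mathbf T|$ for every $t$. By Tonelli's theorem, $\omega$-a.e.\ curve satisfies $|\bw(\gamma(t))|=1$ for a.e.\ $t$.

Choose a $\sigma$-compact set of full $\omega$-measure consisting of such solutions. Let $Z$ be its image under $\gamma\mapsto\gamma(0)$, intersected with $B\times\T$. Since $|\sigma|\le|\mathbf T|$ on $B\times\T$, the set $Z$ has full $|\sigma|$-measure there. By \eqref{E_V} the chosen curves are hypograph curves as long as they stay in $B\times\T$.

Step 3. Let $\gamma$ be one of these curves, with $\gamma(0)=(x,s)\in Z$. Let $[t^-,t^+]\subset[-2,2]$ be the maximal interval containing $0$ on which $\gamma_x\equiv x$, and suppose that it is not a single point. We lift $\gamma_s$ to $\R$. For a.e.\ $t\in[t^-,t^+]$ we have
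\begin{equation*}
\dot\gamma_s=\beta(\gamma_s)\in\{-1,1\},\qquad\mbox{where }\beta:=-\operatorname{sgn}g(x,\cdot).
\end{equation*}
If $F$ is a primitive of $\beta$, then $(F\circ\gamma_s)'=\beta(\gamma_s)\dot\gamma_s=1$ a.e. Hence $\gamma_s$ is injective on $[t^-,t^+]$, and so it is monotone with unit speed.

It follows that $g(x,\cdot)$ has a constant strict sign a.e.\ on an arc of length $t^+-t^-$. The same holds on the opposite arc, because $g(x,\cdot)$ is $\pi$-periodic. By \eqref{E_median} we get $t^+-t^-\le\pi/2$. In particular $[t^-,t^+]\subset(-2,2)$, and it remains to restrict $\gamma$ to a small neighborhood of this interval.
\end{proof}

Let $X$ be the set of points of $\Omega\setminus\Theta$ at which $m$ has vanishing mean oscillation. For each $x\in X$ we fix $z_x\in\Su$ and radii $r_j\to0$ such that
\begin{equation}\label{E_blowup}
\int_{B_{r_j}(x)}|m-z_x|\,dy=o(r_j^2),\qquad\nu(B_{r_j}(x))=o(r_j).
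\end{equation}
No measurability of $x\mapsto z_x$ will be needed. The next lemma says that a hypograph curve can reach $x$, or leave it, only at a level $s$ in the closed hypograph of $z_x$. It takes the place of the non-crossing property in \cite{M_Burgers}.

\begin{lemma}\label{L_barrier}
Let $\gamma$ be a hypograph curve on a compact interval $I$, and let $t_0$ be an endpoint of $I$. Assume that $\gamma(t_0)=(x,s_0)$ with $x\in X$, and that $\gamma_x$ is not constant in any neighborhood of $t_0$ in $I$. Then $\tilde z_x\cdot e^{is_0}\ge0$.
\end{lemma}

\begin{proof}
Suppose not, and choose $\delta\in(0,1/2)$ such that $\chi(z_x,s)=0$ for $|s-s_0|\le2\delta$. Let $\varphi_\pm\ge0$ be smooth functions with integral $1$, supported in $s_0\pm(\delta,2\delta)$. Set $\Phi:=\Phi_{\varphi_+-\varphi_-}$, so that $\Phi(z_x)=0$. We will show that the flux of $W:=\Phi(m)$ across the curve is too large for \eqref{E_blowup}.

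Step 1. Let $|s-s_0|<\delta/2$ and $\chi(z,s)=1$. The half circle $\{\chi(z,\cdot)=1\}$ contains $s$, so it contains the support of $\varphi_+$ or that of $\varphi_-$. By \eqref{E_wedge},
\begin{equation}\label{E_flux}
\xi(z,s)\wedge\Phi(z)=\kappa(z)\int_\T(\varphi_+-\varphi_-)(s')\,\chi(z,s')\sin(s'-s)\,ds'\ge e^{-b}\sin(\delta/2),
\end{equation}
because $(\varphi_+-\varphi_-)(s')\sin(s'-s)\ge(\varphi_++\varphi_-)(s')\sin(\delta/2)$.

Step 2. Take positively oriented orthonormal coordinates $(y_1,y_2)$ centered at $x$, with the first axis along $v(s_0)$. Since $|v|^2-c^2=1$, we have $\xi_1(z,s_0)\ge|v(s_0)|-|c(s_0)|>0$ for every $z\in\Su$. After shrinking $I$ we can assume that $|\gamma_s-s_0|<\delta/2$ on $I$, and that $\xi_1(z,\gamma_s)$ is bounded below by a positive constant, uniformly in $z$.

The image of $\gamma_x$ is then the graph $y_2=\psi(y_1)$ of a Lipschitz function on a nondegenerate interval having $0$ as an endpoint. We take this interval to be $[0,r_*]$, the other case being identical. The times at which $\dot\gamma_x$ vanishes or does not exist, or at which the properties of a hypograph curve fail, correspond to a null set of $y_1$. So for a.e.\ $y_1$ the point $(y_1,\psi(y_1))$ is a Lebesgue point of $m$, and by \eqref{E_flux}
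\begin{equation}\label{E_flux2}
W_2(y_1,\psi(y_1))-\psi'(y_1)W_1(y_1,\psi(y_1))\ge c_0
\end{equation}
for a constant $c_0>0$.

As in \cite[Section 2]{M_Burgers}, the Lebesgue values are also one-sided traces:
\begin{equation}\label{E_trace}
\lim_{\e\to0}\frac1\e\int_0^\e\int_0^{r_*}\big|W(y_1,\psi(y_1)+u)-W(y_1,\psi(y_1))\big|\,dy_1\,du=0 .
\end{equation}
To see this, insert $W(y_1',\psi(y_1'))$ and average over $|y_1'-y_1|<\e$. One term vanishes in the limit by the Lebesgue point property and dominated convergence. The other vanishes by the continuity of translations in $L^1$.

Step 3. Let $\vartheta\in C_c^\infty(0,1)$ be nonnegative with integral $1$. For small $r>0$ and $0<\e<r/2$ we test $\dv W=\mu_\Phi$ with the Lipschitz function
\begin{equation*}
\vartheta(y_1/r)\,k_\e\big(y_2-\psi(y_1)\big),\qquad k_\e(u):=\Big(\min\Big\{\frac u\e,\frac{r-u}{r-\e}\Big\}\Big)^+ .
\end{equation*}
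It is supported in $B_{Lr}(x)$, with $L$ independent of $r$ and $\e$. We isolate the contribution of $k_\e'$ on $(0,\e)$ and use \eqref{E_dom}:
\begin{equation*}
\frac1\e\int_0^\e\!\!\int\vartheta(y_1/r)\,(W_2-\psi'W_1)(y_1,\psi(y_1)+u)\,dy_1\,du\le C\nu(B_{Lr}(x))+\frac Cr\int_{B_{Lr}(x)}|W|\,dy .
\end{equation*}
By \eqref{E_trace} and \eqref{E_flux2}, the limit of the left-hand side as $\e\to0$ is at least $c_0r$. On the other hand $|W|\le C|m-z_x|$, since $\Phi(z_x)=0$. For $r=r_j/L$ the right-hand side is thus $o(r)$ by \eqref{E_blowup}, a contradiction.
\end{proof}

We can now pair the two families of curves.

\begin{proposition}\label{P_pair}
For every $\varphi\in C^\infty(\T)$ the measure $\mu_{\Phi_\varphi}$ is concentrated on $\Theta$.
\end{proposition}

\begin{proof}
By \eqref{E_kin} we have $\mu_{\Phi_\varphi}=-\big(\int\varphi'g\,ds\big)\nu$. It is therefore enough to prove that $|\sigma|((\Omega\setminus\Theta)\times\T)=0$. The measure $\nu\llcorner(\Omega\setminus\Theta)$ vanishes on sets of finite $\Ha$-measure \cite[Theorem 2.56]{AFP}. By Theorem \ref{T_DLO} it follows that $\nu$-a.e.\ point of $\Omega\setminus\Theta$ belongs to $X$.

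Let $B$ and $Z$ be as in Lemma \ref{L_repr}. Let $(x,s)\in Z$ with $x\in X$, and let $\gamma$ be the corresponding curve. Lemma \ref{L_barrier}, applied on $[t_1,t^-]$ and on $[t^+,t_2]$, gives
\begin{equation*}
\tilde z_x\cdot e^{i\gamma_s(t^-)}\ge0\qquad\mbox{and}\qquad\tilde z_x\cdot e^{i\gamma_s(t^+)}\ge0 .
\end{equation*}
The point $s$ lies on an arc of length at most $\pi/2$ with endpoints $\gamma_s(t^\pm)$. Hence
\begin{equation}\label{E_half}
\tilde z_x\cdot e^{is}\ge0 .
\end{equation}

Now set $Z':=\{(x,s)\in Z:(x,s+\pi)\in Z\}$. Through every point of $Z'$ there pass both a curve of the hypograph and a curve of the epigraph. Since $g$ is $\pi$-periodic, $Z'$ has full $|\sigma|$-measure in $B\times\T$. If $(x,s)\in Z'$ and $x\in X$, then \eqref{E_half} holds for both $s$ and $s+\pi$, so that $\tilde z_x\cdot e^{is}=0$. The section $Z'_x$ thus contains at most two points, and
\begin{equation*}
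|\sigma|\big((X\cap B)\times\T\big)=\int_{X\cap B}\int_{Z'_x}|g(x,s)|\,ds\,d\nu(x)=0 .
\end{equation*}
We conclude by covering $\Omega$ with countably many such balls.
\end{proof}

\section{Lower semicontinuity and concentration of the entropy production}
In this section we prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{T_main}]
Step 1. Compactness. Let $\nu_k:=|m_k^+-m_k^-|^p\,\Ha\llcorner J_{m_k}$. Since $m_k\in\Sp(\Omega)$, Theorem \ref{T_DLO} gives
\begin{equation}\label{E_muk}
\mu_\Phi[m_k]=n\cdot\big(\Phi(m_k^+)-\Phi(m_k^-)\big)\,\Ha\llcorner J_{m_k}
\end{equation}
for every entropy $\Phi$. By \eqref{E_cubic} we get $|\mu_\Phi[m_k]|\le\|h_\Phi\|_\infty\nu_k$, so $(m_k)$ is precompact by Theorem \ref{T_comp}.

Assume now that $m_k\to m$ in $L^1_\loc(\Omega)$. Passing to a subsequence, we can assume that $I_p(m_k)$ converges to the lower limit of the original sequence and that $\nu_k\overset*\rightharpoonup\nu$ in $\Omega$. Then $\nu(\Omega)\le\lim_kI_p(m_k)$. The field $m$ solves \eqref{E_eik}, and $\mu_\Phi[m_k]\to\mu_\Phi[m]$ in the sense of distributions. Hence $m\in\A(\Omega)$ and \eqref{E_dom} holds.

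Step 2. Lower semicontinuity. Fix a frame $(b,\eta)$ and $\tau\in\T$. By \eqref{E_muk} and Lemma \ref{L_envelope} we have $3K_p(b)|\mu_{\Psi_\tau}[m_k]|\le\nu_k$, and in the limit $3K_p(b)|\mu_{\Psi_\tau}[m]|\le\nu$. Restricting to $J_m$ and using Theorem \ref{T_DLO}, we obtain
\begin{equation}\label{E_lower}
3K_p(b)\,\big|n\cdot\big(\Psi_\tau(m^+)-\Psi_\tau(m^-)\big)\big|\,\Ha\llcorner J_m\le\nu .
\end{equation}
The functions $3K_p(b)|n\cdot[\Psi_\tau]|$ are continuous on the separable metric space of jumps. Their supremum \eqref{E_envelope} is therefore the pointwise supremum of a countable subfamily. Inequality \eqref{E_lower} is preserved under finite maxima of the densities, by partitioning $J_m$, and under increasing limits. Hence
\begin{equation*}
|m^+-m^-|^p\,\Ha\llcorner J_m\le\nu ,
\end{equation*}
and (i) follows.

Step 3. The kinetic equation in the limit. Let $p<3$, choose $q\in(1,\infty)$ with $3-1/q\ge p$, and fix a frame. The constants in this step may depend on the frame. By \eqref{E_muk} and Lemma \ref{L_jump},
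\begin{equation}\label{E_kink}
\dv_x\big(\chi(m_k,s)\xi(m_k,s)\big)=\partial_s\sigma_k,\qquad\sigma_k:=G_k(x,s)\,(\Ha\llcorner J_{m_k})\otimes\Le^1 ,
\end{equation}
where $G_k(x,\cdot)$ is the function \eqref{E_G} associated with the jump of $m_k$ at $x$. Indeed, \eqref{E_kink} holds against test functions of the form $\zeta(x)\varphi(s)$, and hence against all test functions.

Since $z\mapsto\tilde z$ is a diffeomorphism, the function $G$ in \eqref{E_G} is bounded by $C|[z]|^2$ and vanishes outside a set of measure at most $C|[z]|$. Therefore $\|G\|_{L^{q'}(\T)}\le C|[z]|^{3-1/q}\le C|[z]|^p$, where $q'$ is the conjugate exponent. For every $\phi\in C_c(\Omega\times\T)$ this gives
\begin{equation*}
\Big|\int\phi\,d\sigma_k\Big|\le C\int_\Omega\|\phi(x,\cdot)\|_{L^q(\T)}\,d\nu_k(x).
\end{equation*}
Up to a subsequence $\sigma_k\overset*\rightharpoonup\sigma$, and in the limit
\begin{equation*}
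\Big|\int\phi\,d\sigma\Big|\le C\int_\Omega\|\phi(x,\cdot)\|_{L^q(\T)}\,d\nu(x)\le C\,\nu(\Omega)^{1/q'}\|\phi\|_{L^q(\nu\otimes\Le^1)} .
\end{equation*}
Thus $\sigma=g\,(\nu\otimes\Le^1)$ with $g\in L^{q'}(\nu\otimes\Le^1)\subset L^1(\nu\otimes\Le^1)$. The function $g$ is $\pi$-periodic in $s$, because every $G_k$ is. Finally $\chi(m_k,s)\xi(m_k,s)\to\chi(m,s)\xi(m,s)$ in $L^1_\loc(\Omega\times\T)$, so \eqref{E_kink} passes to the limit and gives \eqref{E_kin}.

Step 4. Concentration. By Step 3 and Proposition \ref{P_pair}, in every frame the measures $\mu_{\Psi_\tau}[m]$ are concentrated on the set $\Theta$ in \eqref{E_Theta}, which does not depend on the frame. Let $\Phi$ be any entropy and let $\Phi_j$ be as in Lemma \ref{L_dense}. By \eqref{E_dom},
\begin{equation*}
|\mu_\Phi|(\Omega\setminus\Theta)=|\mu_{\Phi-\Phi_j}|(\Omega\setminus\Theta)\le\|h_\Phi-h_{\Phi_j}\|_\infty\,\nu(\Omega)\to0 .
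\end{equation*}
The set $\Theta$ is a countable union of Borel sets of finite $\Ha$-measure \cite[Theorem 2.56]{AFP}. Hence $|\mu_\Phi|(\Theta\setminus J_m)=0$ by Theorem \ref{T_DLO}. We conclude that $\mu_\Phi$ is concentrated on $J_m$, which is (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_conj}]
Let $1\le p\le3$ and let $m_k\to m$ be $\BV$ solutions. If $\liminf_kI_p(m_k)$ is finite, we apply Theorem \ref{T_main}(i) to a subsequence realizing it; otherwise there is nothing to prove. Lower semicontinuity fails for $p>3$ by \cite{ADM} and for $0<p<1$ by \cite{BM}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C_min}]
By Theorem \ref{T_main}, a minimizing sequence in $\mathcal C\cap\Sp(\Omega)$ has a subsequence converging to some $m\in\mathcal C$. By (ii) we have $m\in\Sp(\Omega)$, and by (i) the field $m$ is a minimizer.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ARS} F.~Alouges, T.~Rivi\`ere and S.~Serfaty, \emph{N\'eel and cross-tie wall energies for planar micromagnetic configurations}, ESAIM Control Optim. Calc. Var. 8 (2002), 31--68.

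\bibitem{ADM} L.~Ambrosio, C.~De Lellis and C.~Mantegazza, \emph{Line energies for gradient vector fields in the plane}, Calc. Var. Partial Differential Equations 9 (1999), 327--355.

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{AG87} P.~Aviles and Y.~Giga, \emph{A mathematical problem related to the physical theory of liquid crystal configurations}, Proc. Centre Math. Anal. Austral. Nat. Univ. 12 (1987), 1--16.

\bibitem{AG99} P.~Aviles and Y.~Giga, \emph{On lower semicontinuity of a defect energy obtained by a singular limit of the Ginzburg--Landau type energy for gradient fields}, Proc. Roy. Soc. Edinburgh Sect. A 129 (1999), 1--17.

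\bibitem{BM} P.~Bochard and A.~Monteil, \emph{A necessary condition for lower semicontinuity of line energies}, Calc. Var. Partial Differential Equations 56 (2017).

\bibitem{DLO} C.~De Lellis and F.~Otto, \emph{Structure of entropy solutions to the eikonal equation}, J. Eur. Math. Soc. 5 (2003), 107--145.

\bibitem{DKMO} A.~DeSimone, R.~V.~Kohn, S.~M\"uller and F.~Otto, \emph{A compactness result in the gradient theory of phase transitions}, Proc. Roy. Soc. Edinburgh Sect. A 131 (2001), 833--844.

\bibitem{IM} R.~Ignat and B.~Merlet, \emph{Entropy method for line-energies}, Calc. Var. Partial Differential Equations 44 (2012), 375--418.

\bibitem{JP} P.-E.~Jabin and B.~Perthame, \emph{Compactness in Ginzburg--Landau energy by kinetic averaging}, Comm. Pure Appl. Math. 54 (2001), 1096--1109.

\bibitem{JK} W.~Jin and R.~V.~Kohn, \emph{Singular perturbation and the energy of folds}, J. Nonlinear Sci. 10 (2000), 355--390.

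\bibitem{LLP} X.~Lamy, A.~Lorent and G.~Peng, \emph{On Aviles--Giga limit states with $L^p$ entropy productions}, arXiv:2604.01439.

\bibitem{LM} X.~Lamy and E.~Marconi, \emph{Rectifiability of entropy productions for weak solutions of the 2D eikonal equation with supercritical regularity}, preprint.

\bibitem{M_Burgers} E.~Marconi, \emph{The rectifiability of the entropy defect measure for Burgers equation}, arXiv:2004.09932.

\bibitem{M_micro} E.~Marconi, \emph{Rectifiability of entropy defect measures in a micromagnetics model}, arXiv:2011.13065.

\bibitem{M_AG} E.~Marconi, \emph{Characterization of minimizers of Aviles--Giga functionals in special domains}, Arch. Ration. Mech. Anal. 242 (2021), 1289--1316.

\end{thebibliography}

\end{document}
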